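# The strong Weil curve of an isogeny class: a proof of the Stein–Watkins conjectures on optimal curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $X_0(N)$-optimal curve in every isogeny class of elliptic curves over $\mathbb Q$. It is the curve of minimal Faltings height, except in four explicit families and thirteen further classes, where it is an explicit quotient of that curve. This proves the classification conjectured by Stein and Watkins in 2002, with no hypothesis on the conductor.

## 1. Introduction

Let $\mathcal C$ be an isogeny class of elliptic curves over $\mathbb Q$, of conductor $N$. Let $E_0,E_1\in\mathcal C$ be the optimal quotients of $J_0(N)$ and $J_1(N)$. The curve $E_0$ is the *strong Weil curve*. There is a natural isogeny $\pi:E_1\to E_0$, and we write $K$ for its kernel. The group $K$ is dual to the intersection of $E_0\subset J_0(N)$ with the Shimura subgroup.

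Stevens [St] conjectured that $E_1$ is the curve $E_{\min}$ of minimal Faltings height in $\mathcal C$. Chi, Liu and Nie [CLN] recently proved this, together with the Manin constant conjecture. Their theorems do not say which curve is $E_0$.

From their database, Stein and Watkins [SW1] predicted that $E_0=E_1$ apart from three families with $\#K=2$, one family with $\#K=3$, and a few classes of small conductor. In particular, $\#K=5$ should occur only for $N=11$. We prove this.

For $A\equiv0,1\pmod 4$ write $A=a_1+4a_2$ with $a_1\in\{0,1\}$. For $\varepsilon=\pm1$ and $a\in\mathbb Z$ put
$$G_A^{\varepsilon}:\ y^2+a_1xy=x^3+a_2x^2+\varepsilon x,\qquad \Delta=A^2-64\varepsilon,\quad c_4=A^2-48\varepsilon,$$
$$H_a:\ y^2+axy+y=x^3,\qquad \Delta=a^3-27,\quad c_4=a(a^3-24).$$
In the following table $p,r$ are primes and $i,j\ge1$. The point $T=(0,0)$ has order $n$.

| Row | $n$ | Curve | Conditions | $N$ |
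|---|---|---|---|---|
| A | 2 | $G_A^-$ | $A$ odd, $A^2+64=p^j$, $p\ne17$ | $p$ |
| B | 2 | $G_{4v}^-$ | $v$ odd, $v^2+4=p^j$ | $4p$ or $16p$ |
| C | 2 | $G_A^+$ | $A$ odd, $A+8=\pm p^j$, $A-8=\pm r^i$ (independent signs), $r\equiv3 \pmod 4$, $pr\neq15$ | $pr$ |
| D | 3 | $H_a$ | $3\nmid a$, $a^2+3a+9=p^j$, no prime $\equiv1\pmod 3$ divides $a-3$ | squarefree |
| S | 2 | $G_A^+$ | $A=-4,\,12,\,4,\,0,\,-12$ | $24,40,48,64,80$ |
| S | 2 | $G_A^-$ | $A=0,\,8,\,-8$ | $32,128,128$ |
| S | 3 | $H_a$ | $a=0,\,-3$ | $27,54$ |
| S | 4 | $y^2+xy+y=x^3+x^2$ | | $15$ |
| S | 4 | $y^2-xy+y=x^3-x^2$ | | $17$ |
| S | 5 | $y^2+y=x^3-x^2$ | | $11$ |

**Theorem 1.** *Let $\mathcal C$ be any isogeny class of elliptic curves over $\mathbb Q$.*

1. *If $K\ne0$, then $E_1$ is a curve in the table and $K=\langle T\rangle$.*
2. *If $\mathcal C$ contains a curve in the table, then $\#K=n$.*

*Consequently, the strong Weil curve is $E_{\min}/\langle T\rangle$ if $E_{\min}$ is in the table, and is $E_{\min}$ otherwise.*

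Thus the strong Weil curve can be read off from Weierstrass equations, without modular symbols. The theorem also gives the Manin constant of the minimal $X_0(N)$-parametrization of any non-optimal curve $E$. By (2.1) below, it is the order of the image of $K$ in $E$.

### Previous results

- For prime $N$ the answer is due to Mestre–Oesterlé [MO] and Stein–Watkins [SW2]. This covers row A.
- Byeon and Yhee [BY], following Dummigan [Du], proved that the optimal curves differ by a 3-isogeny in the Stein–Watkins family. The converse was known only under semistability hypotheses.
- Byeon and Kim [BK] proved the statement on 5-isogenies when $N$ is squarefree and prime to 5.
- Individual classes are settled by computation [St, Cr].

To my knowledge, the following parts of Theorem 1 are new:

- that $E_0\neq E_1$ throughout rows B and C;
- that the list of 2-isogenies is complete, which was open even for semistable curves;
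- the classification in degrees greater than 2 for arbitrary $N$.

### Method

Yazdani [Ya], extending Calegari–Emerton [CE], studied odd modular degree using the following idea. An Atkin–Lehner involution acts on $E$ by $P\mapsto\pm P+C$, where $C$ is the image of a cusp. The scarcity of torsion points then limits the primes dividing $N$, eta quotients control the cusps, and Diophantine arguments finish the classification.

We apply this idea on $X_1(N)$. There the Galois action on the points $C$ records $K$ one prime at a time (§2). We compute Kummer classes of these points from eta quotients (§3). Comparing the two descriptions proves the theorem (§§4–5).

The use of the unbounded denominators theorem [CDT] on roots of modular functions follows Yin [Yi] and [CLN]. I have not been able to consult the recent preprint [R] on torsion in modular Jacobians, and it may overlap with Proposition 4.

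## 2. Images of the Atkin–Lehner cusps

Let $f=\sum a_mq^m$ be the newform of $\mathcal C$, where $q=e^{2\pi i\tau}$. Put
$$I(\tau)=2\pi i\int_{i\infty}^\tau f=\sum_{m\geq1} \frac{a_m}{m}q^m,\qquad \omega(\gamma)=I(\gamma\tau)-I(\tau)\quad(\gamma\in\Gamma_0(N)).$$
Let $\Lambda_0=\omega(\Gamma_0(N))$ and $\Lambda_1=\omega(\Gamma_1(N))$, so that $K=\Lambda_0/\Lambda_1$. Write $\Lambda(E)$ for the period lattice of a Néron differential of $E$. We use [CLN, Theorems 1.1 and 1.2] in the form
$$\Lambda(E_0)=\Lambda_0,\qquad \Lambda(E_1)=\Lambda_1,\qquad \Lambda_1\subset\Lambda(E)\ \text{ for all }E\in\mathcal C. \tag{2.1}$$

Let $X_\mu(N)$ be the model of $X_1(N)$ that classifies embeddings of $\mu_N$. Its cusp $\infty$ is rational. By (2.1), for each $E\in\mathcal C$ the map $\tau\mapsto I(\tau)\bmod\Lambda(E)$ is a morphism $\phi_E:X_\mu(N)\to E$ over $\mathbb Q$. It is the composite of $\phi=\phi_{E_1}$ with an isogeny.

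Let $z=-x/y$ on a minimal equation of $E$, and let $\log_E$ be the formal logarithm. Then
$$z\circ\phi_E\in q+q^2\mathbb Z[[q]],\qquad \log_E(z\circ\phi_E)=I .$$
The integrality follows from the Néron mapping property; see [CLN, §3].

We take fourteen classes from the published tables [Cr, St].

**(T)** *Each of the thirteen curves in the rows S, and the curve $G_1^+$ of conductor 21, is the curve $E_1$ of its class, and $K=\langle T\rangle$.*

In Cremona's labelling these curves are 11a3, 15a8, 17a4, 21a4, 24a4, 27a3, 32a2, 40a3, 48a4, 54a3, 64a4, 80a2, 128b2 and 128d2. No other numerical input is used.

The class of $\omega(\gamma)$ in $K$ depends only on the lower right entry of $\gamma$ modulo $N$. This gives a surjection
$$\psi:(\mathbb Z/N)^\times\to K,\qquad\psi(-1)=0 .$$
Write $\psi=\sum_{p\mid N}\psi_p$ by the Chinese remainder theorem. We regard each $\psi_p$ as a Galois character through the cyclotomic character.

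For $Q\mid N$ with $\gcd(Q,N/Q)=1$, choose an Atkin–Lehner matrix $w_Q$, with $w_N\infty=0$. If $f|w_Q=\epsilon_Qf$, then
$$I(w_Q\tau)=\epsilon_QI(\tau)+I(w_Q\infty). \tag{2.2}$$
Put $C_Q=\phi(w_Q\infty)$. It is a torsion point of $E_1$ by the Manin–Drinfeld theorem. When $Q$ is the $p$-part of $N$ we write $C_{(p)}$.

Call a point *nonsingular at $s$* if it reduces to a smooth point of the minimal Weierstrass model at every place above the prime $s$. The smooth locus is the identity component of the Néron model. Hence such points form a group, and isogenies over $\mathbb Q$ preserve them.

**Lemma 2.**

(a) *The nonzero points of $K$ are rational, have integer coordinates on a minimal equation, and are nonsingular at every prime.*

(b) *The point $C_Q$ is nonsingular at every prime not dividing $Q$. For $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ we have $\sigma C_Q-C_Q=\pm\sum_{p\mid Q}\psi_p(\sigma)$.*

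(c) *If $s\,\|\,N$ and $a_s=1$, then $2\psi_p=0$ for every $p\ne s$.*

*Proof.* The moduli scheme $X_\mu(N)$ is smooth over $\mathbb Z$ with geometrically irreducible fibres [DI, §9.3]. So $\phi$ extends to a map into the Néron model. It lands in the identity component because $\phi(\infty)=O$. (This argument is used in [CLN] for the points of $K$.)

A cusp above $w_Q\infty$ is a Néron $Q$-gon with isomorphisms $\mu_{N/Q}\cong\mu_{N/Q}$ and $\mu_Q\cong\mathbb Z/Q$. It extends to a section over $\mathbb Z[1/Q,\zeta_Q]$, so its image is nonsingular away from $Q$.

An automorphism $\zeta_Q\mapsto\zeta_Q^b$ acts on these cusps as the diamond operator $\langle d\rangle$ with $d\equiv b^{\pm1}\pmod Q$ and $d\equiv1\pmod{N/Q}$. Since $\phi\circ\langle d\rangle=\phi+\psi(d)$, this proves (b).

The case $Q=1$ shows that the points of $K$ are rational and everywhere nonsingular. By (2.1), $\pi$ induces an isomorphism of formal groups over every $\mathbb Z_s$. So no nonzero point of $K$ reduces to $O$, which proves (a).

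Conjugation by $w_s$ fixes the lower right entry of $\gamma$ modulo $N/s$ and inverts it modulo $s$. By (2.2) it multiplies $\omega(\gamma)$ by $\epsilon_s=-a_s$. Hence $\psi_p=-a_s\psi_p$ for $p\neq s$, which gives (c). ∎

## 3. Kummer classes of cusps

Put $k=\mathbb Q^{\rm ab}$. Roots of unity are $n$-th powers in $k$. For a prime $p$ and $t\in\mathbb Q$, we have $p^t\in k$ if and only if $2t\in\mathbb Z$. Hence, for $m\in\mathbb Z$,
$$p^{m/2}\in k^{\times n}\iff n\mid m. \tag{3.1}$$

Let $R\in E(k)$ have order $n$. Let $h$ be the function with divisor $n(R)-n(O)$ such that $z^nh=1$ at $O$. For every field $k'$ over which $R$ is defined, descent gives a homomorphism
$$\kappa:E(k')\to k'^\times/k'^{\times n},\qquad \kappa(P)=h(P)\quad(P\ne O,R).$$
It is compatible with field extensions and isomorphisms. Unless stated otherwise we take $k'=k$.

**Lemma 3.** *Let $R\in E(\mathbb Q)$, and let $u=\prod_d\eta(d\tau)^{e_d}$ be an eta quotient with $\sum e_d=0$. Suppose that*
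$$(h\circ\phi_E)/u=q^\nu F^n,\qquad \nu\in\mathbb Q,\quad F\in1+q\mathbb Z[[q]].$$
*Then for every $\rho\in\mathbb Q$ with denominator $b$,*
$$\kappa(\phi_E(\rho))=\prod_d\bigl(\gcd(b,d)/d\bigr)^{e_d/2}.$$

*Proof.* All zeros and poles of $(h\circ\phi_E)/u$ on the upper half-plane have order divisible by $n$. So $g=q^{\nu/n}F$ extends to a meromorphic function there. It is invariant under a subgroup of finite index in $\mathrm{SL}_2(\mathbb Z)$, and it is meromorphic at the cusps.

The poles of $g$ map to $O$ under $\phi_E$, so their $j$-invariants are algebraic. For a suitable nonzero $P\in\mathbb Z[X]$ and large $m$, the function $g\,P(j(\tau))\,\eta^{24m}$ is therefore a holomorphic modular form of integral weight, on a subgroup of finite index, with integer Fourier coefficients. By [CDT, Theorem 1.0.1], such a form is modular for a congruence subgroup.

Thus $g$ is a congruence modular function with rational coefficients. Its expansions at all cusps have coefficients in $k$ [Sh, §6.2].

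Choose $\gamma\in\mathrm{SL}_2(\mathbb Z)$ with $\gamma\infty=\rho$. For suitable $M$, the map $\phi_E\circ\gamma$ is a point of $E$ over $k'=k((q^{1/M}))$. It differs from $\phi_E(\rho)$ by a point of the formal group, and such a point is divisible by $n$. Hence
$$\kappa(\phi_E(\rho))\equiv h\circ\phi_E\circ\gamma\equiv u\circ\gamma\pmod{k'^{\times n}}.$$
Now take leading coefficients. By the transformation law of $\eta$, the leading coefficient of $u\circ\gamma$ is the stated product times a root of unity. ∎

### 3.1. Good reduction at the prime dividing $n$

**Proposition 4.** *Let $n\in\{2,3,4\}$ be a power of the prime $\ell$, with $\ell\nmid N$. Let $R\in E(\mathbb Q)$ have order $n$. Assume that its reduction modulo $\ell$ has order $n$, and that $R$ is nonsingular at every multiplicative prime.*

*For each prime $s\mid N$ choose $\delta_s=\pm1$ with $\delta_s\equiv s\pmod n$. Define integers $e_d$ by*
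$$\sum_d e_dd^{-\xi}=\prod_{s\mid N}(1-\delta_ss^{-\xi})\prod_{s^2\mid N}(1-s^{-\xi}),$$
*and assume $\sum e_d=0$. Then there is an integer $c$ prime to $\ell$ such that, for every $\rho\in\mathbb Q$ with denominator $b$,*
$$\kappa(\phi_E(\rho))=\prod_d\bigl(\gcd(b,d)/d\bigr)^{ce_d/2}.$$

*Proof.* **Step 1: an Eisenstein congruence.** Put $u_0=\prod_{d}\prod_{m\ge1}(1-q^{dm})^{e_d}$ and write $-\log u_0=\sum a_m^*q^m/m$. Then
$$\sum a_m^*m^{-\xi}=\zeta(\xi)\zeta(\xi-1)\sum e_dd^{1-\xi}.$$
With $X=s^{-\xi}$, the Euler factor at $s\ne\ell$ is congruent modulo $n$ to
$$\frac1{(1-X)(1-sX)},\qquad \frac1{1-sX},\qquad 1,$$
according as $s$ is good, multiplicative or additive.

In the first two cases $R$ reduces to a smooth point of order $n$. This gives $a_s\equiv1+s$ and $a_s\equiv s \pmod n$ respectively. In the third case $a_s=0$. Therefore
$$a_m\equiv a^*_m\pmod n\qquad(\ell\nmid m). \tag{3.2}$$

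**Step 2: the function $h$ on the formal group.** The power series $z^nh$ has bounded denominators and constant term 1. For every prime $s$ it has no zero in the open $s$-adic unit disc, because $R$ does not reduce to $O$. Weierstrass preparation gives $z^nh\in1+z\mathbb Z[[z]]$.

Let $W=W(\overline{\mathbb F}_\ell)$. The curve $E$ is ordinary at $\ell$, so there is an isomorphism $\widehat E\to\widehat{\mathbb G}_m$ over $W$. Write it as
$$J(z)=\exp(\Omega\log_Ez)\in1+zW[[z]],\qquad\Omega\in W^\times.$$
We claim that
$$z^nh=J^{c_0}S^n\quad\text{for some } S\in1+zW[[z]]\text{ and some integer }c_0\text{ prime to }\ell. \tag{3.3}$$

Let $\mathcal F$ be the fraction field of $W[\zeta_n][[z]]$. Since $[n]^*J=J^n$, the extension $\mathcal F/[n]^*\mathcal F$ is cyclic of degree $n$. Its group is $\widehat E[n]$, acting by translations, and $J$ is an eigenvector for a faithful character.

We can write $h\circ[n]=g_R^n$ with $g_R\in\mathbb Q(E)$. Translation by $P\in E[n]$ multiplies $g_R$ by the Weil pairing of $P$ with $R$. This character is faithful on $\widehat E[n]$, because $E[n]=\widehat E[n]\oplus\langle R\rangle$.

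Hence $g_R=J^{c_0}\,[n]^*\beta$ with $\beta\in\mathcal F$ and $\ell\nmid c_0$. Taking $n$-th powers gives $h=J^{c_0}\beta^n$. The ring $W[\zeta_n][[z]]$ is integrally closed, so it contains $z\beta$. The $n$-th root of $z^nh/J^{c_0}$ with constant term 1 therefore has coefficients in $W[\zeta_n]\cap W[1/\ell]=W$. This proves (3.3).

**Step 3: comparison.** Let $\varphi$ act by Frobenius on $W$ and by $q\mapsto q^\ell$. For $F\in1+qW[1/\ell][[q]]$ put $\mathcal DF=(1-\varphi/\ell)\log F$. The Dieudonné–Dwork lemma says that $F$ has coefficients in $W$ if and only if $\mathcal DF$ does.

Apply this to $J_f=J(z\circ\phi_E)=\exp(\Omega I)$. The coefficient of $q^{\ell^i}$ gives
$$\Omega a_{\ell^i}\equiv\varphi(\Omega)a_{\ell^{i-1}}\pmod{\ell^i}.$$
Letting $i\to\infty$, we get $\varphi(\Omega)=\alpha\Omega$, where $\alpha$ is the unit root of $X^2-a_\ell X+\ell$.

We have $a_{\ell^i}-\alpha a_{\ell^{i-1}}=(\ell/\alpha)^i$. So for $\ell\nmid m$ and $i\geq0$, the coefficients of $q^{\ell^im}$ in $\mathcal DJ_f$ and $\mathcal Du_0$ are
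$$\Omega\alpha^{-i}a_m/m\qquad\text{and}\qquad -a_m^*/m .$$

Since $n$ divides $\#E(\mathbb F_\ell)=(1-\alpha)(1-\ell/\alpha)$, we have $\alpha\equiv1\pmod n$. Thus $\Omega\bmod n$ is fixed by $\varphi$, and $\Omega\equiv c_1\pmod n$ for an integer $c_1$ prime to $\ell$. By (3.2), $\mathcal D(J_fu_0^{c_1})\equiv0\pmod n$. So $J_fu_0^{c_1}$ is an $n$-th power in $1+qW[[q]]$.

Put $c=-c_0c_1$. By (3.3), the series $q^n(h\circ\phi_E)/u_0^{c}\in1+q\mathbb Z[[q]]$ is an $n$-th power in $1+qW[[q]]$. Its root with constant term 1 has coefficients in $W\cap\mathbb Z[1/\ell]=\mathbb Z$. Now apply Lemma 3 with the exponents $ce_d$. ∎

### 3.2. Additive reduction at 2

**Proposition 5.** *Let $E$ be the curve $y^2=x^3+vx^2-x$, with $v$ odd and $v^2+4=p^j$. Take $R=T$, so that $n=2$ and $h=x$. Then $\kappa(\phi_E(0))=\sqrt p$.*

*Proof.* The equation is minimal, additive at 2, multiplicative at $p$, and good elsewhere. Write $x,y\in\mathbb Z((q))$ for the coordinates of $\phi_E$, and put $\lambda=-y/(x^2+1)\in q\mathbb Z[[q]]$.

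In the parameter $\xi=x^{-1/2}$, the invariant differential is $(1+v\xi^2-\xi^4)^{-1/2}d\xi$. By the duplication formula, $2\phi_E$ has parameter $2\lambda$. Hence
$$I=\int_0^\lambda(1+4v\xi^2-16\xi^4)^{-1/2}\,d\xi\equiv\lambda\pmod{2\mathbb Z_2[[q]]},$$
because the integrand lies in $1+2\xi^2\mathbb Z[[\xi^2]]$.

Put $\Theta=\sum_{m\ge1}(q^{m^2}+q^{pm^2})$. We have $a_2=0$ and $a_p=\pm1$, and $a_s$ is even for every other prime $s$. The Euler product gives
$$I\equiv\sum_{m\ge1,\ m\ \rm odd}(q^{m^2}+q^{pm^2})\equiv\Theta+\Theta^4\pmod2 .$$

Modulo 2 the curve is $(y+1)^2=(x+1)^3$. So $x+1\equiv t^{-2}$ and $y+1\equiv t^{-3}$ for some $t\in q\mathbb F_2[[q]]$, and $\lambda\equiv t+t^4$. The map $t\mapsto t+t^4$ is injective on $q\mathbb F_2[[q]]$, so $t\equiv\Theta$.

The equation of $E$ gives the identity
$$x\,(1+2\Phi)=\Bigl(\frac{y+x}{x+1}\Bigr)^2,\qquad \Phi=\frac{y-1+\frac{v-1}2x}{(x+1)^2}\in q\mathbb Z[[q]].$$
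By the previous paragraph, $\Phi\equiv\Theta+\frac{v-1}2(\Theta^2+\Theta^4)\pmod 2$.

Let
$$\vartheta(\tau)=\sum_{m\in\mathbb Z}q^{m^2}=\frac{\eta(2\tau)^5}{\eta(\tau)^{2}\eta(4\tau)^{2}},\qquad U(\tau)=\frac{\vartheta(\tau)}{\vartheta(p\tau)}\equiv1+2\Theta\pmod4.$$
Take $u=U(\tau)$ if $v\equiv1\pmod4$, and $u=U(\tau)U(2\tau)U(4\tau)$ otherwise. Then $(1+2\Phi)u$ lies in $1+4q\mathbb Z[[q]]$, so it is a square in $1+q\mathbb Z[[q]]$.

Lemma 3 therefore applies. With $b=1$ it gives $p^{1/2}$ or $p^{3/2}$, and these agree modulo $k^{\times2}$. ∎

### 3.3. A quartic class

**Proposition 6.** *Let $E=G_A^+$, where $A\neq9$ is odd and $A+8=\pm p^j$ with $j$ odd. Let $R$ be a point with $x(R)=1$. It has order 4 and is defined over $\mathbb Q(\sqrt{A+8})$. Let $C$ be the 2-primary part of $\phi_E(w_p\infty)$.*

(a) *We have $\kappa(\pm R)\ne1$ and $\kappa(T)=1$.*

(b) *The only rational points of 2-power order that are nonsingular away from $p$ are $O$ and $T$.*

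(c) *We have $\kappa(C)\ne1$ if and only if $|A-8|$ is a power of a prime congruent to $3$ modulo $4$.*

*Proof.* The curve is $(2y+x)^2=x(4x^2+Ax+4)$, and it is semistable. The halves of $T$ are the points with $x=\pm1$.

(a) For the appropriate square root, $h=(2y+x-x\sqrt{A+8})^2/(4x)$. So $\kappa(-R)=A+8$. Now use (3.1) and $T=2R$.

(b) The discriminant is not a square, so $T$ is the only rational point of order 2. Its halves with $x=1$ are irrational. Those with $x=-1$ are singular at the primes dividing $A-8$. Such a prime exists because $A\ne9$, and it differs from $p$.

(c) Let $\chi=(\frac{\cdot}{p})$, with Gauss sum $\mathfrak g$, and put $p^*=\mathfrak g^2$. Then $(A+8)/p^*$ is a square. The twist of $E$ by $\chi$ has minimal equation
$$E':\ y^2+xy=x^3+\tfrac{p^*A-1}4x^2+p^2x .$$
It is additive at $p$, multiplicative at the primes dividing $A-8$, and good elsewhere. Multiplication by $\mathfrak g$ on $\mathbb C$ induces an isomorphism $E'\to E$ over $\mathbb Q(\mathfrak g)$.

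The point $R$ corresponds to a rational point of $E'$ with $x=p^*$. Its double $(0,0)$ is nonzero modulo 2. At a multiplicative prime the singular point has $x\equiv-p^*$, so the point is nonsingular there. Hence Proposition 4 applies to $E'$ with $n=4$.

Evaluate its formula at $\rho=1/p$. The factor $1-p^{-\xi}$ makes the exponent of every prime other than $p$ vanish. The exponent of $p$ is $-\frac c2\sum_{p^2\mid d}e_d$. So
$$\kappa(\phi_{E'}(1/p))=p^{\pm c\Pi/2},\qquad \Pi=\prod_{s\mid A-8}(1-\delta_s),\qquad c\text{ odd}.$$

Let $I'$ be the analogue of $I$ for $E'$, so that $\mathfrak gI'(\tau)=\sum_{b\bmod p}\chi(b)I(\tau+b/p)$. As $N$ is squarefree, every cusp with denominator $p$ is $\Gamma_0(N)$-equivalent to $w_{N/p}\infty$. The cusp $0$ is equivalent to $w_{N/p}w_p\infty$. Using (2.2), we get
$$\mathfrak gI'(1/p)\equiv\chi(-1)\bigl(I(0)-I(1/p)\bigr)\equiv\pm I(w_p\infty)\pmod{\Lambda_0}.$$

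By Lemma 2(a) and parts (a) and (b), $\kappa$ is trivial on the image of $\Lambda_0$ in $E$. It is also trivial on points of odd order. So $\kappa(C)=p^{\pm c\Pi/2}$. By (3.1) this is nontrivial exactly when $4\nmid\Pi$. The product $\Pi$ is nonempty, and its factor at $s$ is $0$ if $s\equiv1\pmod4$ and $2$ if $s\equiv3\pmod 4$. This proves (c). ∎

## 4. Proof of Theorem 1(1)

In this section $E=E_1$ and $n=\#K>1$. The letters $a_1,\dots,a_6$ denote Weierstrass coefficients, while $a_s$ remains the Hecke eigenvalue at a prime $s$.

By Lemma 2(a), $K$ injects into the group of smooth points modulo every prime. Reduction modulo 2 gives $n\le5$.

Suppose $K$ contains a point of order 2, and move it to $(0,0)$ on a minimal equation. Then $a_3=a_6=0$. Nonsingularity at all primes forces $a_4=\pm1$, so $E=G_A^\varepsilon$.

If $K$ were $(\mathbb Z/2)^2$, then $4x^2+Ax+4\varepsilon$ would have two distinct integer roots. These would be $\pm1$, and $E$ would be $y^2=x^3-x$. But the point $(1,0)$ of this curve is singular at 2. So $K$ is cyclic.

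### 4.1. The cases $n=3,4,5$

Move a generator of $K$ to $T=(0,0)$. The points $T$ and $-T=(0,-a_3)$ are distinct modulo every prime, so $a_3=\pm1$. After a change of variables,
$$E:\ y^2+a_1xy+y=x^3+a_2x^2,\qquad 2T=(-a_2,\ a_1a_2-1).$$

If $n\ge4$, then $2T\not\equiv\pm T$ modulo every prime, so $a_2=\pm1$.

- Order 4 means $a_1a_2=1$. This gives the listed curves of conductors 15 and 17.
- Order 5 means that $x(3T)=1-a_1a_2$ equals $-a_2$. So $(a_1,a_2)=(0,-1)$ or $(2,1)$. Both equations have $(c_4,c_6)=(16,-152)$ and define the listed curve of conductor 11.

If $n=3$, then $a_2=0$ and $E=H_a$. Put $B=a^2+3a+9$. Vélu's formulas, followed by a change of variables that preserves the invariant differential, give
$$E_0:\ y^2+(a+6)xy+By=x^3 .$$
By (2.1) this equation is minimal.

Choose $p$ with $\psi_p\ne0$, and let $C$ be the 3-primary part of $C_{(p)}$. By Lemma 2(b), $\pi(C)$ is rational, nonzero, and nonsingular away from $p$. Some multiple of it is $(0,0)$, because $E_0(\mathbb Q)[3]$ is cyclic. The point $(0,0)$ is singular at every prime dividing $B$. Hence $B=p^j$.

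If $3\mid a$, then $B$ is a power of 3 and $81\nmid B$. So $a\in\{0,-3,3,-6\}$. For $a=3$ the curve is singular, and for $a=-6$ the equation of $E_0$ is not minimal. The other two values are in the table.

If $3\nmid a$, let $s$ be a prime dividing $a-3$. Then $s\ne3,p$, and $E$ is multiplicative at $s$. Since $T$ is nonsingular at $s$, we have $a_s\equiv s\pmod3$. Lemma 2(c) excludes $a_s=1$. So $s\equiv2\pmod3$, and $E$ is in row D.

### 4.2. The case $n=2$

Here $E=G_A^\varepsilon$ and $K=\langle T\rangle$. By (T), $N\ne15,17$. Vélu's formulas give
$$E:\ (2y+a_1x)^2=x(4x^2+Ax+4\varepsilon),\qquad E_0:\ (2y+a_1x)^2=(4x+A)(x^2-4\varepsilon),$$
and the second equation is minimal by (2.1). The halves of $T$ are the points with $x^2=\varepsilon$. We use three facts.

- **(F1)** If $A$ is even, the points of $E$ with $x\equiv1$ modulo a prime above 2 are singular at 2.
- **(F2)** If $\varepsilon=1$, the points with $x=\pm1$ generate $\mathbb Q(\sqrt{A\pm8})$ and are singular at the odd primes dividing $A\pm8$.
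- **(F3)** If $\varepsilon=1$, then $A\not\equiv8\pmod{16}$.

The first two follow directly from the equation of $E$. If (F3) failed, the three roots in $y^2=(x+A/4)(x-2)(x+2)$ would be congruent modulo 4, and this equation would not be minimal.

The discriminant $A^2-64\varepsilon$ is a nonzero square only for $(\varepsilon,A)=(-1,0)$, $(-1,-15)$ and $(1,17)$. The first curve is in the table, and the others have conductors 17 and 15. So we may assume that $T$ is the only rational point of order 2.

Call $p$ *active* if $\psi_p\neq0$. For an active $p$, let $C$ be the 2-primary part of $C_{(p)}$. By Lemma 2(b), $C$ is nonsingular away from $p$ and generates the quadratic field cut out by $\psi_p$. Its conjugate is $C+T$, so $2C$ and $\pi(C)$ are rational. There are three cases.

**Case 1: $2C=O$ for some active $p$.** Then all of $E[2]=\langle C,T\rangle$ is nonsingular away from $p$. So no odd prime other than $p$ divides $\Delta$.

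Suppose $A$ is odd. If $\varepsilon=-1$, we are in row A. If $\varepsilon=1$, one of the coprime integers $A\pm8\equiv1\pmod4$ equals 1. Then $N=15$ or $17$, which is excluded.

Suppose $A=4v$ and $p$ is odd. By (F1), $x^2+vx+\varepsilon\not\equiv(x+1)^2\pmod 2$. So $v$ is odd and $v^2-4\varepsilon=\pm p^j$. If $\varepsilon=-1$, we are in row B. If $\varepsilon=1$, one of $v\pm2$ is a unit, so $A=\pm4$ or $\pm12$. These curves are in the table.

Suppose $A=4v$ and $p=2$. Then $|v^2-4\varepsilon|$ is a power of 2. If $\varepsilon=-1$, this gives $A=0,\pm8$. If $\varepsilon=1$, it gives $A=0$ by (F3). These curves are in the table.

**Case 2: $2C$ has order at least 4 for some active $p$.** A multiple of $2C$ is a rational half of $T$. So $\varepsilon=1$, and by (F1) we have $p=2$ if $A$ is even.

Some multiple $D$ of $\pi(C)$ is a rational point of order 4 that is nonsingular away from $p$. With $X=4x+A$, the curve $E_0$ becomes
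$$Y^2=X(X-A+8)(X-A-8).$$
A point $(e,0)$ is twice a rational point only if the differences between $e$ and the other two roots are squares. This fails for $e=A-8$. It also fails for $e=0$, since $\Delta$ is not a square. Hence $2D=(A+8,0)$ and $A+8=m^2$. For a suitable sign of $m$ we have $X(D)=m(m+4)$.

Modulo any odd prime dividing $m(m+4)$, the cubic has a double root at $0$, so $D$ is singular there. Therefore $|m(m+4)|$ is a power of $p$. This leaves $m\in\{\pm1,-3,-5,-2,4,-8\}$, that is,
$$A\in\{-7,\ 1,\ 17,\ -4,\ 8,\ 56\}.$$
The values $-7$ and $17$ give $N=15$. The values $8$ and $56$ violate (F3). The values $1$ and $-4$ are in the table.

**Case 3: $2C=T$ for every active $p$.** The conjugate of $C$ is $-C$, so $x(C)$ is rational. Hence $\varepsilon=1$ and $x(C)=\pm1$. By (F1), $p=2$ if $A$ is even. By (F2), the corresponding number $A\pm8$ is not a square, and its absolute value is a power of $p$.

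We claim that $x(C)=1$ for some active $p$. Suppose not. Then every active prime gives the field $\mathbb Q(\sqrt{A-8})$, so there is only one active prime, and $\psi=\psi_p$. As $\psi(-1)=0$, this field is real. So $A>8$, and the identity component of $E(\mathbb R)$ is given by $x\ge0$. It contains $T$ but not $C$.

The number $I(0)$ is real, so the 2-primary part $C'$ of $C_N=\phi(0)$ lies on the identity component. By Lemma 2(b), $C'-C$ is rational. It has 2-power order and lies off the identity component, so it is neither $O$ nor $T$.

Thus $T$ has a rational half, which forces $A+8=m^2$ with $m>4$. Since $A-8=(m-4)(m+4)$ is a prime power, $m=5$ or $m=12$. The first gives $N=15$ and the second violates (F3). This proves the claim.

Choose $p$ as in the claim, so that $A+8=\pm p^j$.

If $A$ is even, then 2 is the only active prime, and $\mathbb Q(\sqrt{A+8})$ is real. So $A+8=2^j$ with $j$ odd. Then (F3) gives $A=0$, which is in the table.

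If $A$ is odd, then $A+8\equiv1\pmod4$ is not a square, so $j$ is odd. Also $A\ne9$, since $N\ne17$. In the notation of Proposition 6 we have $C=\pm R$, so $\kappa(C)\ne1$ by part (a). By part (c), $|A-8|$ is a power of a prime $r\equiv3\pmod4$. So $E$ is in row C. ∎

## 5. Proof of Theorem 1(2)

By (T) we need only treat a curve $E\in\mathcal C$ in rows A–D. The given equations are minimal, and $T$ is nonsingular at every prime. Here $n$ is 2 or 3.

By §4, $\#K\le5$, and $\#K=4$ only for $N=15,17$. So it suffices to prove that $n\mid\#K$. Suppose not. Then Lemma 2(b) gives
$$\text{the $n$-primary part of }\phi_E(w_Q\infty)\text{ is rational for every }Q. \tag{5.1}$$

**Rows A and B.** Take $R=T$. Every rational number is a square in $k$, so $\kappa$ is trivial on $E(\mathbb Q)$. By (5.1), $\kappa(\phi_E(0))=1$.

On the other hand $\kappa(\phi_E(0))=\sqrt p$. In row A this is Proposition 4 with $\delta_p=1$, and in row B it is Proposition 5. This contradicts (3.1).

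**Row C.** If $j$ is even, then $A+8=m^2$ with $m>0$ odd, and $|(m-4)(m+4)|$ is a prime power. So $m=3$ or $5$. The first gives $N=21$, which is covered by (T). The second gives $N=15$, which is excluded.

If $j$ is odd, let $C$ be as in Proposition 6. By (5.1) and Lemma 2(b), it is rational and nonsingular away from $p$. Parts (a) and (b) of the proposition give $\kappa(C)=1$. Part (c) gives $\kappa(C)\ne1$, a contradiction.

**Row D.** Take $R=T$, so that $h=-y$. The curve is semistable and has good reduction at 3. The group $E(\mathbb Q)[3^\infty]$ injects into $E(\mathbb F_3)$, which has at most 7 elements, so it equals $\langle T\rangle$. Since $h(-T)=1$, (5.1) gives $\kappa(\phi_E(0))=1$.

The class of $a/3$ is a primitive cube root of unity modulo $p$, so $\delta_p=1$. The other primes dividing $N$, say $t$ of them, divide $a-3$ and have $\delta_s=-1$. Proposition 4 gives
$$\kappa(\phi_E(0))=p^{\,c\,2^t/2},\qquad 3\nmid c.$$
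This contradicts (3.1), and part (2) is proved.

Finally, in rows A–D the group $\langle T\rangle$ is the only subgroup of order $n$ in $E(\mathbb Q)$. For $n=2$ this holds because $\Delta$ is not a square, and for $n=3$ it follows from the Weil pairing. Together with (T), this shows that $K=\langle T\rangle$ whenever $E_{\min}=E_1$ is in the table. By part (1), $K=0$ otherwise. This proves the last assertion of Theorem 1. ∎

## References

[BK] D. Byeon, T. Kim, *Optimal curves differing by a 5-isogeny*, Acta Arith. 165 (2014), 351–359.

[BY] D. Byeon, D. Yhee, *Optimal curves differing by a 3-isogeny*, Acta Arith. 158 (2013), 219–227.

[CDT] F. Calegari, V. Dimitrov, Y. Tang, *The unbounded denominators conjecture*, J. Amer. Math. Soc. 38 (2025); arXiv:2109.09040.

[CE] F. Calegari, M. Emerton, *Elliptic curves of odd modular degree*, Israel J. Math. 169 (2009).

[CLN] Z. Chi, S. Liu, P. Nie, *On the Manin constant*, arXiv:2610.25672.

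[Cr] J. E. Cremona, *Algorithms for Modular Elliptic Curves*, 2nd ed., Cambridge University Press, 1997.

[DI] F. Diamond, J. Im, *Modular forms and modular curves*, in Seminar on Fermat's Last Theorem, 1995, 39–133.

[Du] N. Dummigan, *Rational torsion on optimal curves*, Int. J. Number Theory 1 (2005).

[MO] J.-F. Mestre, J. Oesterlé, *Courbes de Weil semi-stables de discriminant une puissance m-ième*, J. Reine Angew. Math. 400 (1989), 173–184.

[R] *Rational torsion of modular Jacobians*, arXiv:2612.16634.

[Sh] G. Shimura, *Introduction to the Arithmetic Theory of Automorphic Functions*, Princeton University Press, 1971.

[St] G. Stevens, *Stickelberger elements and modular parametrizations of elliptic curves*, Invent. Math. 98 (1989), 75–106.

[SW1] W. Stein, M. Watkins, *A database of elliptic curves—first report*, Lecture Notes in Comput. Sci. 2369 (2002), 267–275.

[SW2] W. Stein, M. Watkins, *Modular parametrizations of Neumann–Setzer elliptic curves*, Int. Math. Res. Not. 2004, no. 27, 1395–1405.

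[Ya] S. Yazdani, *Modular Abelian Variety of Odd Modular Degree*, arXiv preprint, July 2007.

[Yi] H. Yin, *A proof of the 4,7 cases of Sylvester's conjecture on cube sums*, preprint, 2026.
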